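# Factorization in quantum higher Teichmüller theory for every semisimple group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hilbert space form of the Fock–Goncharov modular functor conjecture for every split semisimple adjoint group, every positive Planck constant and every essential simple closed curve. We deduce the Frenkel–Ip conjecture on tensor products of positive representations in all Lie types, and we extend the mapping class group representations to closed surfaces. The cutting isomorphism is constructed as a wave operator for the Dehn twist, and the main step is its asymptotic completeness.

## 1. Introduction

Le [Le] constructed cluster structures on moduli spaces of framed $G$-local systems for classical $G$. Goncharov and Shen [GS] did so for all $G$. By the quantization of Fock and Goncharov [FG1], these structures give projective unitary representations of mapping class groups. Le asks in [Le, §7] whether they form a modular functor. This is the conjecture of [FG1, §6.2], restated in [GS, §2]: cutting a surface along a curve should decompose its Hilbert space equivariantly into a direct integral of Hilbert spaces of the cut surface.

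**Previous results.** For $PGL_2$, Kashaev [Ka] diagonalized the Dehn twist and Teschner [Te] constructed the modular functor. For $PGL_n$, Schrader and Shapiro proved the unitarity of the $q$-Toda Whittaker transform [SS2], which is the analytic core of the conjecture. They later proved its algebraic version [SS3].

A special case is the conjecture of Frenkel and Ip [FI] that positive representations of split real quantum groups are closed under tensor product. This is known for $\mathfrak{sl}_2$ [PT] and $\mathfrak{sl}_n$ [SS1, SS2]. These results rest on explicit eigenfunctions. To my knowledge, both conjectures were open outside type $A$.

**Notation.** Let $G$ be split, semisimple and adjoint, of rank $r$. Let $\mathfrak h$ be the real span of its simple roots $\alpha_i$, with a Weyl-invariant inner product. The scale of this inner product is the Planck constant, and it is arbitrary. Put $d_i=(\alpha_i,\alpha_i)/2$ and $q_i=e^{\pi\mathrm i d_i}$. Let $C\subset\mathfrak h$ be the open dominant chamber, and put $\lambda^*=-w_0\lambda$.

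A *marked surface* $S$ is oriented, admits an ideal triangulation, and has a marked point on each component and on each boundary circle. Interior marked points are *punctures*. A *curve* is simple and closed, and does not bound a disc with at most one puncture. Cutting along a curve $\gamma$ and shrinking the two new circles to punctures $p_\pm$ gives a marked surface $S_\gamma$.

Section 2 recalls the Hilbert space $\mathcal H_{S,\chi}$ with central character $\chi$, the logarithmic quantum cluster coordinates $x^T$ of a triangulation $T$, and the projective representation $R$ of the mapping class group. Section 3 defines a triangulation $T'$ of $S_\gamma$ and an explicit linear map $J_T$ from its coordinates to those of $T$. Let $\tau$ be the Dehn twist about $\gamma$, with the handedness fixed in Lemma 4.

**Theorem A.** *Let $S$ be any marked surface and $\gamma$ any curve on it.*

1. *The strong limits*
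$$e^{\mathrm i y^{T'}(v)}=\lim_{n\to\infty}R(\tau)^n\,e^{\mathrm i x^T(J_Tv)}\,R(\tau)^{-n}$$
*exist. As $T$ varies, they are the quantum cluster coordinates of a single representation of $S_\gamma$ on $\mathcal H_{S,\chi}$.*
2. *There is a unitary isomorphism of representations of $S_\gamma$, unique up to a phase depending on $\lambda$,*
$$\mathcal H_{S,\chi}\cong\int_C^\oplus\mathcal H_{S_\gamma,\chi_\lambda}\,d\lambda .$$
*Here $\chi_\lambda$ extends $\chi$ by the monodromies $\lambda,\lambda^*$ at the new punctures.*
3. *This isomorphism is equivariant for all mapping classes preserving $\gamma$ and $\chi$. The Dehn twist acts by a constant times $e^{\mathrm i|\lambda|^2/4\pi}$.*
4. *Cuts along disjoint, non-isotopic curves commute.*
5. *A Dehn-twist-invariant element of the quantum algebra of regular functions acts on each fibre by its leading Laurent polynomial, as specified in §7.2.*

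**Theorem B.** *For every simple $\mathfrak g$, the positive representations of $U_q(\mathfrak g_{\mathbb R})$ satisfy*
$$\mathcal P_\lambda\otimes\mathcal P_\mu\cong\int_C^\oplus\mathcal P_\nu\otimes\mathcal M_{\lambda\mu}^\nu\,d\nu .$$
*The multiplicity space $\mathcal M^\nu_{\lambda\mu}$ is the Hilbert space of the thrice-punctured sphere. The isomorphism is unitary and intertwines the positive self-adjoint generators.*

**Theorem C.** *For every closed surface $S$ of genus at least two, there is a projective unitary representation $\mathcal H_S$ of its mapping class group with the following property. For every curve $\gamma$, there is a unitary isomorphism $\mathcal H_S\cong\int_C^\oplus\mathcal H_{S_\gamma,(\lambda,\lambda^*)}\,d\lambda$, equivariant for the stabilizer of $\gamma$.*

The conjectures of [FG1, GS] also ask for isomorphisms of Schwartz spaces and of algebras of Laurent polynomials. Beyond A(5), those refinements are not proved here.

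**Method.** We regard the Dehn twist as a time evolution. It is a free Schrödinger evolution perturbed by quantum dilogarithms, all of which push the momentum in a positive direction. A conserved quantum trace, which we write as a sum of squares, bounds the momentum. This makes the perturbations square-summable, and Weyl antisymmetrization then gives completeness.

The analytic ideas come from Cook's method and Kato smoothness [RS], and from Lavine's treatment of repulsive potentials [La]. Limits of infinitely many Dehn twists appear classically in [GMN].

## 2. Preliminaries

### 2.1 Operators

Let $V$ be a real vector space with a skew form $\omega$. A *Weyl representation* consists of self-adjoint operators $x(v)$ satisfying the integrated form of $[x(v),x(w)]=2\pi\mathrm i\,\omega(v,w)$. We often write $v$ for $x(v)$. Irreducible representations are classified by central characters, that is, linear functions on the radical of $\omega$.

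Put
$$N_\psi(v)=\|e^{v/2}\psi\|^2\in[0,\infty].$$
This is lower semicontinuous in $\psi$. Call $\psi$ *entire* if all $N_\psi(v)$ are finite. In an irreducible representation, finite combinations of Hermite functions are entire. They form a common core for any finite set of operators $e^v$, as one sees by averaging $e^{\mathrm iu}\psi$ against a narrow Gaussian in $u$. Cauchy–Schwarz therefore gives
$$N_\psi\big(\tfrac{v+w}2\big)^2\le N_\psi(v)N_\psi(w).\tag{1}$$

We use the following standard properties of the quantum dilogarithm $\Phi=\Phi^d$, $d>0$ [FG1, §4]. It is holomorphic and nonzero for $|\operatorname{Im}z|<\pi(1+d)$, and
$$\overline{\Phi(\bar z)}\,\Phi(z)=1,\qquad\Phi^d(z)=\Phi^{1/d}(z/d),\qquad\Phi(z+\pi\mathrm id)=(1+e^z)\Phi(z-\pi\mathrm id).$$
On closed substrips, $|\Phi(x+\mathrm iy)|^2\asymp(1+e^x)^{y/\pi d}$. Moreover $\Phi=1+O(e^{ax})$ as $x\to-\infty$, for every $a<a_0=\min(1,1/d)$. By Cauchy's estimates, the derivatives of $\Phi$ grow polynomially on $\mathbb R$. We write $\Phi_i=\Phi^{d_i}$.

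For $0<s<1$ put $w(x)=|\Phi(x+\pi\mathrm isd)|^2$. The harmonic function $\log|\Phi|^2$ on $0\le\operatorname{Im}z\le\pi d$ has boundary values $0$ and $\log(1+e^x)$. Poisson's formula gives
$$\log w(x)=\int_{\mathbb R}\frac{\sin\pi s\,\log(1+e^{x-u})}{2\pi d\,(\cosh(u/d)+\cos\pi s)}\,du>0 .$$
Thus $w(x)-1\gtrsim e^{a_0x}$ for $x\le0$. Together with the asymptotics, this gives, for small $\epsilon>0$ and all real $x$,
$$\min(e^x,e^{sx})+e^{-2\epsilon x}|\Phi(x+\pi\mathrm isd)-1|^2\lesssim w(x)-1.\tag{2}$$

**Lemma 1.** *Let $a=\omega(v,c)$.*

*(i) Suppose $N_\psi(v)<\infty$. Let $F$ be bounded on $\mathbb R$, and holomorphic with at most exponential growth on the closed strip between $\mathbb R$ and $\mathbb R+\pi\mathrm ia$. Then*
$$e^{v/2}F(c)\psi=F(c+\pi\mathrm ia)\,e^{v/2}\psi,$$
*and either side is defined if and only if the other is.*

*(ii) If $-d\le a\le0$, then $N_{\Phi(c)\psi}(v)\le N_\psi(v)$.*

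*(iii) Let $a=kd$, where $k\in\{0,1\}$, or $k=2$ and $d<1$. With symmetric $q$-binomial coefficients at $q=e^{\pi\mathrm id}$,*
$$N_{\Phi(c)\psi}(v)=\sum_{t=0}^k{k\brack t}N_\psi(v+tc).$$
*The left side is finite exactly when all terms on the right are. The same holds for $\Phi^{-1}$ when $a=-kd$.*

*Proof.* For $Fe^{-\epsilon z^2}$, statement (i) follows from the Weyl relations by Fourier transformation. Let $\epsilon\to0$. Closedness of $e^{v/2}$ gives one implication. Fatou's lemma and the same identity for $e^{-\epsilon z^2}$ give the other.

Statement (ii) follows because $|\Phi|\le1$ on $-\pi d\le\operatorname{Im}z\le0$.

In (iii), the case $k=0$ is trivial. Otherwise,
$$|\Phi(x+\pi\mathrm ikd)|^2=\sum_t{k\brack t}e^{tx}\asymp1+e^{kx},$$
and $\Phi^{-1}$ is bounded on the strip. So finiteness of either side implies $N_\psi(v)<\infty$. Applying (i) to $e^{tz^2/4\pi\mathrm ia}$ gives $N_\psi(v+tc)=\|e^{tc/2}e^{v/2}\psi\|^2$. Now apply (i) to $\Phi$. The case $a=-kd$ is identical. ∎

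### 2.2 Seeds

We recall the seeds of [FG2, GS] in a convenient notation. Conventions in the literature differ by reversal of orientation and inversion of all coordinates, neither of which affects the results.

A *word* consists of letters $E_i$ (sign $\varepsilon=1$) and $F_i$ (sign $\varepsilon=-1$). We call $i$ the *colour* of the letter. A *path* is a sequence $\mu_0,\dots,\mu_L\in\mathfrak h$ with $\mu_{k-1}-\mu_k=\varepsilon_kn_k\alpha_{i_k}$. The real numbers $n_k$ are its *jumps*. Paths carry the form
$$\omega(\mu,\nu)=\tfrac12\sum_k\varepsilon_k\big[(\mu_k,\nu_{k-1})-(\mu_{k-1},\nu_k)\big].\tag{3}$$
The seed basis consists of the paths equal to $\alpha_i$ on a maximal run of positions not separated by a letter of colour $i$, and to zero elsewhere.

A *decoration* of a triangle $t$ is a choice of apex and a reduced word for $w_0$. Crossing $t$ with the apex on the left, one reads this word in the letters $E_i$. In the opposite direction one reads the reversed word in the letters $F_{i^*}$, and paths are reversed and starred. The space $V_t$ is spanned by the paths and by $r$ vectors belonging to the base. Each base vector $f$ is attached to one letter $k$, and $\omega(f,\mu)=-d_{i_k}n_k(\mu)$ for paths $\mu$. The pairings among base vectors will not matter.

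The frozen coefficients on a co-oriented side define a *weight* $V_t\to\mathfrak h$. On the two sides at the apex, the weights are $\mu_0$ and $\mu_L$. Reversing the co-orientation applies $*$. For a decorated triangulation $T$, let $V_T\subset\bigoplus_tV_t$ be the subspace where the weights agree across every edge.

Consider an oriented arc cutting off a corner $o$ of $t$. Let $\kappa_o(\mu)$ be the constant path $\mu$ in a decoration with apex $o$. This *corner vector* represents the Cartan part of parallel transport along the arc. By (3),
$$\omega(\kappa_o(\mu),v)=\pm\tfrac12\big(\mu,\ \mathrm{wt}_{\rm in}(v)-\mathrm{wt}_{\rm out}(v)\big),\tag{4}$$
with the plus sign when $o$ is on the left.

Mutation at a basis vector $e$ of colour $i$ is described as follows. Put $c=-e$. The linear part $\ell$ sends $e'$ to $c$, and every other new basis vector $f'$ to $f-[\omega(f,c)/d_i]_+c$. The new coordinates are
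$$x'(v)=\Phi_i(c)^*\,x(\ell v)\,\Phi_i(c).$$

We use the following results of [GS, FG1].

**(a) Decorations.** A change of decoration is a sequence of mutations at vectors interior to the triangle. These vectors have zero weights, so by (4) they commute with all corner vectors. Hence weights, corner vectors and (4) make sense in every decoration.

**(b) Flips.** Choose either pair of opposite sides of a quadrilateral, and call them *west* and *east*. Decorate the triangles so that the other two sides are their bases. From west to east, one reads an $E$-word followed by an $F$-word in one triangulation, and the same words in the opposite order in the other. The flip moves the $E$'s past the $F$'s. The swap $E_iF_j\to F_jE_i$ is trivial if $i\ne j$. If $i=j$, it is the mutation at the basis path between the two letters.

**(c) Consistency.** Any Weyl representation of one $V_T$ extends uniquely to a family $(x^T)$ on the same Hilbert space, related by (a) and (b). We call such a family a *representation of $S$*. The irreducible one with central character $\chi$ is $\mathcal H_{S,\chi}$. A mapping class $\phi$ preserving $\chi$ is implemented by a unitary $R(\phi)$, unique up to phase, with $R(\phi)x^T(v)R(\phi)^*=x^{\phi T}(\phi v)$.

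We allow self-folded triangles, by applying (a) and (b) before gluing the outer sides. This is consistent. All relations among flips follow from involutivity, commutation and pentagons [FST, §3]. These are identities involving dilogarithms of vectors interior to polygons, and they persist when the sides are glued.

In the mutation in (b), $c$ is the path $(0,-\alpha_i,0)$. A path with values $\mu_0,\mu_1,\mu_2$ at those three positions satisfies
$$\omega(\mu,c)=\tfrac12(\mu_0+\mu_2,\alpha_i),\tag{5}$$
and base vectors pair nonpositively with $c$. So $\ell$ preserves the endpoints of a path, its jump at each letter, and the base coefficients. Thus a flip $T\to T_1$, in either direction, has the form
$$x^{T_1}(v)=K^*x^T(\ell v)K,\qquad K=\prod\Phi_i(c)^{\pm1}.\tag{6}$$
Match the triangles of $T$ and $T_1$ by their bases. Then:

- The vector $\ell v$ has the same four outer weights as $v$, and differs from $v$ by a constant path in each of the two triangles. These conditions determine $\ell$.
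- Each $c$ has zero outer weights, and $\omega(\mu,c)=(\mu,\alpha_i)$ for a constant west–east path $\mu$.
- All exponents are $+1$ if the $E$-word comes first in $T$.

## 3. The linear algebra of cutting

A *multicurve* $\Gamma$ is a family of disjoint, non-isotopic curves. Put it in normal position with respect to $T$. In each triangle, its complement consists of a *central piece*, which meets all three sides, and *strips* running around the corners.

The strips join into chains. No chain closes up, since no two curves are parallel and none encircles a single puncture. Collapsing the chains gives a triangulation $T'$ of the cut surface $S_\Gamma$, with the same triangles as $T$.

A vector $v\in V_{T'}$ assigns a weight to each chain. Define
$$(J_Tv)_t=v_t+\sum_{\text{strips in }t}\kappa_o(\text{weight of the strip}),$$
where $o$ is the corner that the strip runs around. On either side of an edge of $T$, the weight of $J_Tv$ is the sum of the weights of the segments of that edge. So $J_Tv\in V_T$.

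For an oriented normal loop $\beta$, let $P_\beta(\mu)\in V_T$ be the sum of $\kappa_o(\mu)$ over its corner arcs. Define $\delta_\beta:V_T\to\mathfrak h$ by
$$\omega(P_\beta(\mu),v)=(\mu,\delta_\beta(v)).$$
For a small loop around a puncture, (4) telescopes, so $P_\beta$ is central. Its value is the monodromy parameter of the puncture.

**Lemma 2.** *The map $J_T$ preserves $\omega$. It sends $P_\beta$ to $P_\beta$ for every loop $\beta$ in $S\setminus\Gamma$. Cutting in stages gives the same $T'$ and $J_T$.*

*Proof.* For linear maps $a,b$ to $\mathfrak h$, write
$$\langle a,b\rangle(v,w)=(a(v),b(w))-(a(w),b(v)).$$
By (4), the terms of $J_T^*\omega-\omega$ in a triangle form a sum over its sides. A side, co-oriented inwards, contributes $\frac12\sum\langle a,b\rangle$, summed over pairs of weights of its segments with $a$ to the left of $b$. Reversing the co-orientation reverses this order and applies the isometry $*$. So the two contributions of each edge cancel.

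The other assertions follow from the definition and the linearity of $\kappa_o$. ∎

The loops around the two punctures created by $\gamma\in\Gamma$ thus map to $P_\gamma(\mu)$ and $P_\gamma(\mu^*)$. It follows that all the vectors $P_\gamma(\mu)$, $\gamma\in\Gamma$, are mutually orthogonal, and that $\delta_\gamma J_T=0$.

In a quadrilateral, $\Gamma$ cannot join both pairs of opposite sides. We always choose west and east in (6) so that no strand joins the two bases. Call the flip *active* if some strand runs from west to east.

**Lemma 3.** *For a flip $T\to T_1$ and $\gamma\in\Gamma$, the map $\ell$ preserves $P_\gamma$. Each $\delta_\gamma(c)$ is a sum of simple roots, one for each west–east strand of $\gamma$.*

*If the flip is active, then $T_1'=T'$ and $\ell J_{T_1}=J_T$.*

*Otherwise $T'\to T_1'$ is a flip. Its data $\ell',c'$ satisfy $\ell J_{T_1}=J_T\ell'$ and $J_Tc'=c$. The same holds for changes of decoration.*

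*Proof.* Work in the quadrilateral. By its characterization, $\ell$ preserves the sum of corner vectors along a west–east strand. It also preserves the sum along a strand cutting off a vertex. The first sum pairs with $c$ by $(\mu,\alpha_i)$ or $(\mu,\alpha_i^*)$, depending on the direction of the strand. For the second sum, (4) telescopes to outer weights of $c$, which vanish.

In the active case, each central piece lies between its base and the nearest west–east strand. The flip does not change how these pieces are connected. The vectors $J_Tv$ and $J_{T_1}v$ have the same outer weights and differ by constant paths, so they correspond under $\ell$.

In the inactive case, the two central pieces are glued directly along the diagonal. Then $J$ only adds sums along strands cutting off vertices, and $\ell$ preserves these. For changes of decoration use (a). ∎

Fix one curve $\gamma$ and abbreviate $P=P_\gamma$, $\delta=\delta_\gamma$. We regard the commuting operators $x^T(P(\mu))$ as one $\mathfrak h$-valued operator $P$. Put
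$$Z_T=e^{|P|^2/4\pi\mathrm i},\qquad\Pi_T=\mathbf 1_C(P).$$
Neither depends on the orientation of $\gamma$. The commutation relations give
$$Z_T^*\,x^T(v)\,Z_T=x^T(Lv),\qquad Lv=v-P(\delta(v)).\tag{7}$$

Call $\gamma$ *admissible* if both $p_+$ and $p_-$ can be joined in $S_\gamma$ to marked points of $S$.

**Lemma 4.** *For every $T$, the map $\delta$ is onto and $\operatorname{im}J_T=\ker\delta$.*

*There is a "model" triangulation $T$ for which $D=R(\tau)^{-1}$, with a suitable phase, is*
$$D=Z_T\,\Phi_{i_m}(c_m)\cdots\Phi_{i_1}(c_1),\qquad\delta(c_k)=\alpha_{i_k}.\tag{8}$$
*Each $c_k$ is linear in the coordinates of some decoration of $T$. If $\beta$ is another curve disjoint from $\gamma$, then $\delta_\beta(c_k)$ is a possibly empty sum of simple roots.*

*If $\gamma$ is admissible, we may take the product in (8) to be a single flip in an annulus made of two triangles.*

*Proof.* One of the new punctures, say $p_-$, can be joined to an old marked point. Choose $T'$ containing a self-folded triangle $\Delta$ around this arc, and choose a half-edge $h$ at $p_+$. Unfold $\Delta$, keeping its base attached, and insert it into the edge of $h$ with its base at the $p_+$ end. This gives a triangulation $T$ of $S$ whose cut is $T'$.

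Orient $\gamma$ so that it runs along the base of $\Delta$ with the apex on its left. All its other corner arcs have the corner on the right. Summing (4) gives
$$\delta(v)=\mathrm{wt}_{\rm in}(v_\Delta)-\mathrm{wt}_{\rm out}(v_\Delta).$$
This map is onto, because these two sides are different edges. If $\delta(v)=0$, subtract the constant path $\mathrm{wt}_{\rm in}(v_\Delta)$ from $v_\Delta$. The result is a vector of $V_{T'}$ that $J_T$ sends to $v$. Lemma 3 transports both conclusions to every triangulation.

Flipping the outgoing side of $\Delta$ moves $\Delta$ to the next half-edge at $p_+$. This flip is active, and the $E$-word comes first. After a full turn around $p_+$ we obtain $\tau T$, where $\tau$ is a Dehn twist about $\gamma$. Its handedness depends only on the orientation of $S$.

Each $\ell$ preserves $\delta$, subtracts $\kappa_o(\delta(v))$ from the triangle being passed, and changes $v_\Delta$ by a constant path. So the composite of these maps with $\tau:V_T\to V_{\tau T}$ differs from $L$ by a constant path supported on $\Delta$. Weights must match across edges, so this difference is zero.

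Each $\ell$ fixes vectors interior to triangles and commutes with changes of decoration. By induction on the flips, we get $x^{\tau T}(\tau v)=K^*x^T(Lv)K$, where $K$ is the product of the dilogarithms of the flips, transported back to $T$ by the maps $\ell$. Now (7) and irreducibility give (8). The claim about $\beta$ follows from Lemma 3.

If $\gamma$ is admissible, enclose $p_+$ in a self-folded triangle too. A full turn is then one flip. ∎

## 4. Wave operators

Let $\Gamma=\{\gamma_j\}$ consist of one or two curves, with operators $P_j,Z_j,\Pi_j,D_j$ as above. For $n=(n_j)$ put $Z^n=\prod Z_j^{n_j}$, and put $\Pi=\prod\Pi_j$. Call $\psi$ a *packet* if it is a Schwartz function and its joint spectral support for the $P_j$ is a compact subset of $C^\Gamma$. Packets are dense in $\operatorname{ran}\Pi$. The notion does not depend on the decoration, since $\Phi(c)$ preserves Schwartz functions.

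**Lemma 5.** *Suppose each $\delta_j(c)$ is a possibly empty sum of simple roots. Put $M=\sum n_j$, summed over the $j$ with $\delta_j(c)\ne0$. For every packet $\psi$,*
$$\|(\Phi(c)^{\pm1}-1)Z^n\psi\|=O(M^{-2}).$$

*Proof.* By (7), $Z^{-n}cZ^n=c-B$, where $B=\sum n_jP_j(\delta_j(c))$. On the spectral support of $\psi$ we have $\epsilon\le B/M\le1/\epsilon$ for some $\epsilon>0$. Choose $g\in C_c^\infty(-\infty,-\epsilon/2)$ with $0\le g\le1$, equal to $1$ near $[-1/\epsilon,-\epsilon]$. Then
$$|\Phi(x)-1|\lesssim e^{-a\epsilon M/2}+|1-g(x/M)|.$$
It suffices to show that $g((c-B)/M)\psi=\psi+O(M^{-2})$.

Write $g(x)=\int\hat g(s)e^{\mathrm isx}\,ds$, and use
$$e^{\mathrm is(c-B)/M}=e^{\mathrm i(sc+\theta s^2)/M}\,e^{-\mathrm isB/M},$$
where $\theta$ is a bounded real scalar. Expand the first factor to first order. On $\psi$, the remainder is $O((1+s^4)M^{-2})$. After integration in $s$, the leading term is $g(-B/M)\psi=\psi$. The first-order terms involve $g'(-B/M)\psi$ and $g''(-B/M)\psi$, which vanish. ∎

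**Proposition 6.** *For every $T$, the operators $W_T(n)=\prod D_j^{-n_j}\,Z_T^n\,\Pi_T$ converge strongly as $\min n_j\to\infty$. The limit $\Omega_T$ is isometric on $\operatorname{ran}\Pi_T$. Under an active flip, $\Omega_{T_1}=\Omega_TK$. Under an inactive flip or a change of decoration, $\Omega_{T_1}=\Omega_T$.*

*Proof.* Lemma 3 gives $Z_{T_1}^n\Pi_{T_1}=K^*Z_T^n\Pi_TK$. In the inactive case $K$ commutes with the $P_j$, so $W_{T_1}=W_T$. In the active case, Lemma 5 gives $W_{T_1}(n)-W_T(n)K\to0$ strongly. This proves the transformation rules, once the limits exist. It also shows that, for each $j$, the following property is independent of $T$:
$$\sup_{l\ge0}\|(W_T(n+le_j)-W_T(n))\psi\|\to0\quad\text{as }\min n\to\infty,\text{ for all }\psi.\tag{9}$$

Assume for the moment that the $D_j$ commute. In the model for $\gamma_j$, formula (8) and Lemma 5 give, for packets,
$$\|(W_T(n+e_j)-W_T(n))\psi\|\le\sum_k\|(\Phi_{i_k}(c_k)-1)Z^n\psi\|=O(n_j^{-2}).$$
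The bound is uniform in the other index. So (9) holds for every $j$ and every $T$, and the limit exists.

This settles the case of one curve. It also shows that the phase of $D$ is the unique one for which the limit exists. By naturality, $R(\phi)DR(\phi)^*=D$ for every $\phi$ preserving $\gamma$. In particular $D_1$ and $D_2$ do commute. ∎

For one curve, $D\Omega_T=\Omega_TZ_T$. The range of $\Omega_T$ is independent of $T$ and invariant under the stabilizer of $\gamma$. On this range put
$$y^{T'}(v)=\Omega_T\,x^T(J_Tv)\,\Omega_T^*.\tag{10}$$
By Lemma 3 and Proposition 6, these operators are unchanged by active flips. Under the other moves they obey the rules (a) and (b) for $S_\gamma$. Since the flip graph is connected, they belong to a single representation of $S_\gamma$. Since $x^T(J_Tv)$ commutes with $Z_T$, the limit formula of A(1) holds on $\operatorname{ran}\Omega_T$.

As $\delta$ is onto, we can choose a linear map $Q:\mathfrak h\to V_T$ with isotropic image and $\delta Q=-\mathrm{id}$. Let $V_0$ be the orthogonal complement of $P(\mathfrak h)\oplus Q(\mathfrak h)$. Then
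$$\mathcal H_{S,\chi}=L^2(\mathfrak h,d\xi)\otimes\mathcal K,\qquad Q(\mu)=(\mu,\xi),\qquad P=-2\pi\mathrm i\nabla_\xi,\tag{11}$$
where $V_0$ acts irreducibly on $\mathcal K$.

We have $\operatorname{im}J_T=P(\mathfrak h)\oplus V_0$. So on the fibre $P=\lambda$, the representation $x^T\circ J_T$ is irreducible, with central character $\chi_\lambda=(\chi\oplus\lambda)\circ J_T$. Therefore
$$\operatorname{ran}\Omega_T\cong\int_C^\oplus\mathcal H_{S_\gamma,\chi_\lambda}\,d\lambda.\tag{12}$$

For two curves, in the decomposition (12) for $\gamma_1$, we have
$$\Omega_T^{\gamma_1\gamma_2}=\Omega_T^{\gamma_1}\int_C^\oplus\Omega_{T'}^{\gamma_2}(\lambda)\,d\lambda.\tag{13}$$
To see this, let $n_1\to\infty$ first. The operator $D_2$ implements the inverse twist about $\gamma_2$ on the coordinates (10). So on each fibre it equals the normalized twist operator of $S_{\gamma_1}$ times a phase $z(\lambda)$. The limit $n_2\to\infty$ exists both with and without this phase. Hence $z=1$ almost everywhere, which gives (13).

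It remains to prove that $\Omega_T$ is onto.

## 5. A bound on the momentum

In this section and the next, $\gamma$ is admissible and $T$ is the annulus model of Lemma 4. Fix an entire unit vector $\psi$ and put
$$\psi_{n,k}=\Phi_{i_k}(c_k)\cdots\Phi_{i_1}(c_1)\,D^n\psi,\qquad n\ge0,\quad0\le k\le m.$$

**Proposition 7.** *For all $\mu$ near $0$, $\ \sup_{n,k}N_{\psi_{n,k}}(P(\mu))<\infty$.*

*Proof.* Different simple factors commute, so we may assume that $G$ is simple. Replacing $\alpha_i$ by $\alpha_i/d_i$ replaces $d_i$ by $1/d_i$, and $c_k$ by $c_k/d_{i_k}$. It does not change the space of paths, the form (3), or any of the operators $P$, $Z$, $\Phi_{i_k}(c_k)$. So we may assume $d:=\min d_i\le1$. Suppose first that $d<1$.

*Step 1: a conserved form.* Consider the $U_q(\mathfrak g)$-module whose highest weight is the highest short root [Ja, Ch. 5A]. It has a basis $v_\beta$, for short roots $\beta$, and $h_i$, for the $r_s$ short simple roots. For short $i$,
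$$E_iv_{-\alpha_i}=F_iv_{\alpha_i}=h_i,\qquad E_ih_j=g_{ij}v_{\alpha_i},\qquad F_ih_j=g_{ij}v_{-\alpha_i}.$$
Here $g_{ii}=[2]$, $g_{ij}=1$ for adjacent nodes, and $g_{ij}=0$ otherwise. All other nonzero matrix entries of the generators are $1$.

For any shuffle of the two words of the annulus, consider closed paths $\mu$ with nonnegative integer jumps. Put
$$a(\mu)=\operatorname{Tr}\big(1_{\mu_0}X_1^{(n_1)}1_{\mu_1}\cdots X_L^{(n_L)}\big)\in\mathbb N[q^{\pm1}].$$
Here $1_\mu$ is a weight projection, and $X_k^{(n)}$ is the divided power of the $k$-th letter. Call $\mu$ *allowed* if this Laurent polynomial is nonzero. Transport paths to $V_T$ by the maps $\ell$, set $q=e^{\pi\mathrm id}$, and define
$$\mathcal T(\varphi)=\sum_{\mu\text{ allowed}}a(\mu)\,N_\varphi(\mu).$$
The domain of $\mathcal T$ consists of the $\varphi$ for which all these $N_\varphi(\mu)$ are finite.

Swapping $E_i$ and $F_j$ with $i\neq j$ changes nothing. Consider a swap $E_iF_i\to F_iE_i$, and put $k=\omega(\mu,c)/d_i$. By (5), the commutation formulas for divided powers [Lu, 23.1.3] say precisely that
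$$a_{\rm old}(\mu)=\sum_t{k\brack t}_{q_i}a_{\rm new}(\mu-tc)\qquad(k\ge0),$$
$$a_{\rm new}(\mu)=\sum_t{-k\brack t}_{q_i}a_{\rm old}(\mu-tc)\qquad(k\le0).$$
These are identities in $\mathbb N[q^{\pm1}]$, so there is no cancellation of supports. In our module $|k|\le2$, with equality only for short $i$.

Lemma 1(iii) now shows that $\Phi_i(c)$ maps the old domain into the new one, and that $\mathcal T_{\rm new}(\Phi_i(c)\varphi)=\mathcal T_{\rm old}(\varphi)$. After the whole flip, the word is a cyclic rotation of the original word. By Lemma 4, $Z$ implements this rotation. Thus $\mathcal T(\psi_{n,k})$, computed with the current shuffle, is independent of $n$ and $k$.

*Step 2: a sum of squares.* The number $[2]=2\cos\pi d$ may be negative, so we cannot simply discard terms of $\mathcal T$.

Call a maximal run of zeros in a nonzero closed path a *pure stay* if it is entered and left through letters of the same colour. An allowed nonzero path with $p$ pure stays has coefficient $[2]^p$. The zero path has coefficient $r_s$.

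An *$i$-excursion* is a maximal cyclic run of positions at which the path equals $\pm\alpha_i$ or lies in a pure stay of colour $i$. Unless it is the whole circle, the values at its two ends are $\pm\alpha_i$.

Partition the nonzero allowed paths into classes. For each short $i$, those with values in $\{0,\pm\alpha_i\}$ form one *cyclic* class. Two other paths are in the same class if they have the same excursions and agree outside the interiors of these.

For each class put $Y=\sum_\nu e^\nu$. The sum is over closed paths $\nu$ such that:

- on each $i$-excursion, $\nu$ has values $\pm\alpha_i/2$ and jumps $0$ or $1$;
- outside the interiors of the excursions, $\nu$ is half the common value of the paths in the class.

Then
$$Y^2=\sum_{\nu,\nu'}e^{\pi\mathrm i\omega(\nu,\nu')}\,e^{\nu+\nu'}.$$
The nonzero sums $\nu+\nu'$ run through the class. Their pure stays are the runs on which $\nu\ne\nu'$. On such a run both paths are constant, and there are two choices for which of them equals $+\alpha_i/2$. By (3), each end of the run contributes $d/2$ to $\omega(\nu,\nu')$ for one choice, and $-d/2$ for the other. No other letter contributes. So each pure stay produces the factor $[2]$, as required.

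For a cyclic class, the two opposite constant paths contribute an additional constant $2$. Hence, on entire vectors,
$$\mathcal T(\varphi)=\sum_{\rm classes}\|Y\varphi\|^2-r_s\|\varphi\|^2.$$
For every short root $\beta$, the constant path $\beta/2=P(\beta/2)$ occurs in some $Y$. Thus, for unit $\varphi$,
$$N_\varphi(P(\beta/2))\le\langle\varphi,Y\varphi\rangle\le(\mathcal T(\varphi)+r_s)^{1/2}.$$
The inequality between the outer terms extends to the domain of $\mathcal T$, by the core property and lower semicontinuity. Step 1 gives
$$N_{\psi_{n,k}}(P(\beta/2))^2\le r_s+\sum_\mu|a(\mu)|\,N_\psi(\mu).\tag{14}$$
The convex hull of the short roots is a neighbourhood of $0$. This proves the proposition for $d<1$.

*Step 3: the case $d=1$.* Replace every $\alpha_i$ by $s\alpha_i$, with $\frac12<s<1$. This keeps $P$ and $Z$, and replaces $\Phi^{d_i}(c)$ by $\Phi^{s^2d_i}(sc)$. The latter converges strongly to $\Phi^{d_i}(c)$ as $s\to1$. The right side of (14) stays bounded. So we get a bound on $N(P(\beta/4))$ that is uniform in $s,n,k$. It passes to the limit by lower semicontinuity. ∎

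## 6. Asymptotic completeness

**Proposition 8.** *If $\gamma$ is admissible, then $\Omega_T$ is onto.*

*Proof.* We show that $Z^{-n}D^n\psi$ converges to a vector $\psi_\infty\in\operatorname{ran}\Pi$. Then $\psi=\Omega_T\psi_\infty$. This suffices, because entire vectors are dense and the range of $\Omega_T$ is closed. We use the coordinates (11) and write $\xi_i=(\alpha_i,\xi)$.

*Step 1: compactness.* Let $\varrho$ be the half-sum of the positive roots. Put $v=sP(\varrho)$, with $s\in(0,1)$ so small that Proposition 7 applies to $\pm v$. Then $\omega(v,c_k)=sd_{i_k}$ for all $k$.

For small $y\in V_0$, Lemma 1(ii) shows that $N(2y-v)$ does not increase along the sequence $\psi_{n,k}$. By (1), $N(y)$ is bounded. So the states $D^n\psi$ have uniformly bounded second moments of $P$, and uniformly bounded harmonic oscillator energy in $\mathcal K$. The same holds for $Z^{-n}D^n\psi$.

Fix a Hermite function $\eta\in\mathcal K$ and put
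$$B=e^{-|P|^2}\otimes\langle\eta|:\ \mathcal H_{S,\chi}\to L^2(\mathfrak h),\qquad u_n=BD^n\psi.$$
By the moment bounds, it suffices to prove that, for every $\eta$, the sequence $Z^{-n}u_n$ converges to a vector in the range of $\mathbf 1_C(P)$.

*Step 2: square-summable errors.* Put $f_{n,k}=B(\psi_{n,k}-\psi_{n,k-1})$, so that
$$Z^{-n-1}u_{n+1}-Z^{-n}u_n=\sum_kZ^{-n}f_{n,k}.\tag{15}$$
We claim that, for some $\epsilon>0$ and every $k$,
$$\sum_n\|e^{\epsilon|\xi_{i_k}|}f_{n,k}\|^2<\infty,\qquad\text{and}\qquad\|(1-\mathbf 1_C(\xi))u_n\|\to0.\tag{16}$$

Fix $k$. Write $i=i_k$, $c=c_k$, $\varphi=\psi_{n,k-1}$ and $\varphi'=\psi_{n,k}$. Let $w$ be the function in (2), for $d=d_i$. Lemma 1 gives
$$a_n:=N_{\varphi'}(v)-N_\varphi(v)=\|(w(c)-1)^{1/2}e^{v/2}\varphi\|^2,$$
$$b_n:=N_\varphi(-v)-N_{\varphi'}(-v)=\|(w(c)-1)^{1/2}e^{-v/2}\varphi'\|^2.$$
Summed over all $n$ and $k$, these nonnegative quantities telescope. Proposition 7 therefore gives $\sum_n(a_n+b_n)<\infty$.

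The operators $B_\pm=Be^{\pm v/2}$ are bounded. For every real $\sigma$ they satisfy
$$\|e^{-\sigma\xi_i}B_\pm u\|\lesssim\|e^{\sigma c}u\|.\tag{17}$$
Indeed, $c+Q(\alpha_i)\in P(\mathfrak h)\oplus V_0$. So, on entire vectors, $e^{-\sigma\xi_i}B_\pm e^{-\sigma c}$ is a Gaussian in $P$ with complex centre, tensored with $\langle e^y\eta|$ for some $y\in V_0$. This operator is bounded.

We have $f_{n,k}=B_-\big(\Phi_i(c+\pi\mathrm isd_i)-1\big)e^{v/2}\varphi$. By (2), and (17) with $\sigma=-\epsilon$,
$$\|e^{\epsilon\xi_i}f_{n,k}\|^2\lesssim a_n .$$
Next split $e^{v/2}\varphi$ into its spectral parts $c\ge0$ and $c<0$. Apply (17) to them with $\sigma=s/2$ and $\sigma=1/2$ respectively. Do the same for $e^{-v/2}\varphi'$. By (2),
$$\|\mathbf 1_{\xi_i\le0}\,e^{-s\xi_i/2}B\varphi\|^2\lesssim a_n,\qquad\|\mathbf 1_{\xi_i\le0}\,e^{-s\xi_i/2}B\varphi'\|^2\lesssim b_n .$$
These three bounds prove the first part of (16). For the second part, note that $B\varphi-u_n=\sum_{j<k}f_{n,j}\to0$ and that every colour $i$ occurs.

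*Step 3: antisymmetrization.* Let $g$ be antisymmetric under the Weyl group $W$, with momentum support in $|P|\le\Lambda$. We claim that
$$\sum_n\|e^{-\epsilon|\xi_i|}Z^ng\|^2\le C_\Lambda\|g\|^2.\tag{18}$$
Let $x$ be the coordinate normal to the wall $\xi_i=0$. The tangential part of $Z$ is unitary and commutes with the weight. So we may work with vector-valued functions of $x$. Since $g$ is odd in $x$,
$$Z^ng(x)=\mathrm{const}\int_0^\Lambda\sin(xp/2\pi)\,e^{-\mathrm inp^2/4\pi}\,\hat g(p)\,dp .$$
Parseval's identity for Fourier series in the variable $p^2$, applied on finitely many periods, gives
$$\sum_n\|Z^ng(x)\|^2\lesssim\int_0^\Lambda\frac{\sin^2(xp/2\pi)}{p}\,\|\hat g(p)\|^2\,dp\lesssim|x|\,\|g\|^2 .$$
Integrating against the weight proves (18).

Let $\mathrm{Alt}=\sum_{\sigma\in W}\operatorname{sgn}(\sigma)\sigma$, acting on $L^2(\mathfrak h)$. It commutes with $Z$. Pair (15) with such a $g$, and use (16), (18) and Cauchy–Schwarz. This shows that $\mathbf 1_{|P|\le\Lambda}Z^{-n}\mathrm{Alt}\,u_n$ is Cauchy in norm. The Gaussian in $B$ controls the region $|P|>\Lambda$ uniformly. So $Z^{-n}\mathrm{Alt}\,u_n$ converges, say to $g_\infty$.

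By the second part of (16), $u_n-\mathbf 1_C(\xi)\,\mathrm{Alt}\,u_n\to0$. Since $Z^{-n}\xi Z^n=\xi+nP$, we obtain
$$Z^{-n}u_n=\mathbf 1_C(P+\xi/n)\,g_\infty+o(1).$$
Finally, $P+\xi/n$ is conjugate to $P$ by $e^{\mathrm i|\xi|^2/4\pi n}$, which tends strongly to $1$. Thus $Z^{-n}u_n\to\mathbf 1_C(P)g_\infty$. ∎

## 7. Proof of Theorem A

### 7.1 Parts (1)–(4)

Suppose $\gamma$ is not admissible. It then bounds a subsurface of positive genus without marked points. Choose a nonseparating curve $\beta$ in that subsurface. Then $\beta$ is admissible in $S$, and $\gamma$ is admissible in $S_\beta$.

By Proposition 8 and (13), cutting along $\beta$ first, $\Omega_T^{\beta\gamma}$ is onto. By (13) in the other order, its range is contained in the range of $\Omega_T^\gamma$. Hence $\Omega_T^\gamma$ is onto for every curve.

Parts (1) and (2) now follow from (10) and (12). Uniqueness holds because the fibres are irreducible and $\lambda$ is among the coordinates of $S_\gamma$.

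For (3), naturality gives $R(\phi)y^{T'}(v)R(\phi)^*=y^{\phi T'}(\phi v)$. So $R(\phi)$ covers the identity of $C$, or covers $\lambda\mapsto\lambda^*$ if $\phi$ reverses $\gamma$. On the fibres it implements $\phi$, which is the defining property of the projective representation of $S_\gamma$. The formula for the twist is the relation $D\Omega_T=\Omega_TZ_T$.

For (4), use Lemma 2 and (13). In either order, the twice-cut coordinates are
$$\Omega_T^{\gamma_1\gamma_2}\,x^T(J_T^{\gamma_1\gamma_2}v)\,(\Omega_T^{\gamma_1\gamma_2})^*.$$

### 7.2 Part (5)

Let $\mathbb L_S$ be the algebra of elements that are Laurent polynomials in every quantum cluster chart. By [FG1, §5], it acts equivariantly on a dense, mapping-class-invariant Schwartz space $\mathcal S$. In each chart, an element $A$ acts as the adjoint of its formal adjoint $A^\dagger$ on Hermite functions.

**Proposition 9.** *Let $A\in\mathbb L_S$ be fixed by $\tau$. Write $A=\sum a_ve^v$ in a cluster chart $T$, and put $A_0=\sum_{\delta(v)=0}a_ve^v$. Let $\varphi=f\otimes\eta$, where $f$ is smooth and compactly supported in $C$ as a function of $P$, and $\eta$ is a Hermite function. Then*
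$$\langle A\psi,\Omega_T\varphi\rangle=\langle\psi,\Omega_TA_0^\dagger\varphi\rangle\qquad\text{for all }\psi\in\mathcal S.$$

Since $\ker\delta=\operatorname{im}J_T$, the operator $A_0$ is expressed in the coordinates of $S_\gamma$. The proposition says that $A$ acts by $A_0$, in the weak sense, on almost every fibre.

*Proof.* Fix $\mu\in C$ and give $e^v$ the degree $(\mu,\delta(v))$. By Lemma 3, active flips act on lowest-degree terms by $\ell$. The other moves are homogeneous and commute with $L$. So, by Lemma 4, $\tau$ acts on lowest-degree terms by $L$.

The $L$-orbit of $v$ is infinite unless $\delta(v)=0$. Hence the lowest-degree part of $A$ has degree zero. As $\mu\in C$ was arbitrary, every exponent of $A$ satisfies $\delta(v)=\sum k_i\alpha_i$ with all $k_i\ge0$.

Let $\theta(z)=\pi^{-1/2}\int_{-\infty}^ze^{-u^2}du$. Choose $\epsilon>0$ with $(\alpha_i,\lambda)>2\epsilon$ for all $i$ and all $\lambda\in\operatorname{supp}f$. Put
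$$\varphi_n=\prod_i\theta(\xi_i-\epsilon n)\,Z^n\varphi.$$
As at the end of §6, $\varphi_n-Z^n\varphi\to0$. Likewise $e^v\varphi_n-Z^ne^v\varphi\to0$ when $\delta(v)=0$, because $e^v$ only shifts the arguments of $\theta$ by fixed imaginary amounts.

For $k>0$ and fixed real $b$, we have $|e^{-kz}\theta(z+\mathrm ib-\epsilon n)|\lesssim e^{-k\epsilon n}$ for all real $z$. So $e^v\varphi_n\to0$ for the other exponents $v$ of $A$.

By the core property and the invariance of $A$,
$$\langle A\psi,D^{-n}\varphi_n\rangle=\langle\psi,D^{-n}A^\dagger\varphi_n\rangle.$$
Let $n\to\infty$. ∎

## 8. Proof of Theorem B

We use the cluster realization of quantum groups [Ip, GS]; see also [IY, §4.3]. Take a disc with two boundary marked points $s,t$. With one puncture, its Hilbert space is $\mathcal P_\nu$. With two punctures it is $\mathcal P_\lambda\otimes\mathcal P_\mu$, with the action given by the coproduct. In both cases the boundary central character is trivial.

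The generators $\mathbf E_i,\mathbf K_i$ are the potentials and corner monomials at $s$. The generators $\mathbf F_i,\mathbf K_i^{-1}$ are those at $t$. When only one triangle meets $s$, each generator at $s$ has the form $e^{x^T(v)}$ for a suitable decoration. Here $v$ is supported on that triangle and has zero weight on the side opposite $s$. The same holds at $t$.

Let $\gamma$ enclose both punctures. Cutting along it gives a once-punctured disc and a thrice-punctured sphere. Theorem A gives the stated direct integral.

Choose $T$ to contain the loop based at $t$ that is parallel to $\gamma$. Then only one triangle meets $s$. For the vectors $v$ just described, $J_Tv=v$. Moreover, $x^T(v)$ is unaffected by mutations inside the loop, so it commutes with $R(\tau)$. By A(1), $y^{T'}(v)=x^T(v)$. Thus $\mathbf E_i$ and $\mathbf K_i$ are intertwined as self-adjoint operators.

The same argument, with the loop based at $s$, treats $\mathbf F_i$. The cut representation does not depend on $T$, so one unitary intertwines all the generators. ∎

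## 9. Proof of Theorem C

Let $S$ be closed. We first add twist coordinates, which reduce the phase function in A(2) to a constant.

**Twist coordinates.** Let $\Gamma\ne\emptyset$ be a multicurve and $T$ a triangulation of $S_\Gamma$. Draw the dual graph of $T$ in $S\setminus\Gamma$. Each $\gamma\in\Gamma$ is the core of an annular face. Choose a *rung*: an arc across this face, with its ends on edges of the graph.

Treat each end of a rung as a *virtual triangle* inserted in the edge, with its base towards $\gamma$. Its vector space consists of all pairs $(\mu_0,\mu_1)\in\mathfrak h^2$, with the form (3) for a single letter. Constant pairs are its apex corner vectors, and they satisfy (4).

Orient both edges parallel to $\gamma$. Require the differences $\mu_0-\mu_1$ at the two ends of the rung to be opposite, say $\delta_\gamma$ on the left and $-\delta_\gamma$ on the right. Matching weights as before defines a space $\widetilde V_T$.

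The maps $\delta_\gamma$ are jointly onto, and their common kernel is $V_T$. By the computation in Lemma 4, the loop on either side of $\gamma$ satisfies $\omega(P(\mu),v)=(\mu,\delta_\gamma(v))$. So the difference of the two loop vectors is central. Take the irreducible Weyl representation of $\widetilde V_T$ with central character zero. Its restriction to $V_T$ is a direct integral over $\mathfrak h^\Gamma$ of irreducible representations of $S_\Gamma$. Let $\mathcal H(\Gamma)$ be the part lying over $C^\Gamma$.

Sliding an end of a rung past a real or virtual triangle is given by the map $\ell$ characterized after (6). It preserves $\omega$ by (4). It only adds $\pm\delta_\gamma$ along the traversed part of the face boundary, so slides commute. Sliding both ends of a rung once around $\gamma$ adds the central difference above, which acts by zero. Thus the position of the rungs is immaterial.

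For a flip, slide the rungs off the diagonal and apply (6). This is well defined, because $\ell$ preserves sums of corner vectors around the vertices of the quadrilateral. The polygon relations persist, since rungs can be slid off the diagonals of a polygon. Hence $\mathcal H(\Gamma)$ is independent of all choices, up to a constant phase.

**Extending $J$.** Let $\Gamma\cup\{\beta\}$ be a larger multicurve, and let $T'$ be the cut of $T$ along $\beta$. Place the new rung at a point where $\beta$ crosses an edge of $T$, between the two adjacent segments. Define $\widetilde J_T:\widetilde V_{T'}\to\widetilde V_T$ by the formula for $J_T$, keeping the old virtual triangles and forgetting the two new ones. This makes sense, because the total weight is conserved across the new rung.

The map $\widetilde J_T$ preserves $\omega$. Indeed, let the two weights at the new rung change from $(a,b)$ to $(a',b')=(a-\delta,b+\delta)$. The only term in the proof of Lemma 2 that no longer cancels is
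$$\tfrac12\langle a',b'\rangle-\tfrac12\langle a,b\rangle=\tfrac12\langle a',a\rangle-\tfrac12\langle b',b\rangle .$$
This is exactly the form of the two forgotten triangles.

Consequently $\widetilde J_T$ preserves $\delta_\beta$ and the $\delta_\gamma$, which are jointly onto. By Lemma 4, it maps their common kernel onto their common kernel. So $\widetilde J_T$ is onto.

Sliding the new rung along $\beta$ changes the two adjacent pieces by opposite corner vectors, so it does not change $\widetilde J_T$. Sliding an old rung has the same effect before and after applying $\widetilde J_T$. With the rungs off the diagonal, the proof of Lemma 3 is unchanged, since it takes place inside the quadrilateral. Cutting in stages again gives the same map, because both maps add the same corner vectors.

**Gluing the spaces together.** Let $U_T$ be the unitary intertwining $x^{T'}$ with $x^T\circ\widetilde J_T$. Both are irreducible with central character zero, so $U_T$ exists and is unique up to a constant. Form $\Omega_T^\beta$ fibrewise. By Theorem A,
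$$I=\Omega_T^\beta U_T:\ \mathcal H(\Gamma\cup\{\beta\})\longrightarrow\mathcal H(\Gamma)$$
is unitary.

Under an active flip, $U_{T_1}=K^*U_T$ and $\Omega_{T_1}=\Omega_TK$. Under the other moves, both are unchanged. So $I$ is independent of $T$, up to a constant. When two curves are added, (13) identifies the composite with the joint wave operator times the intertwiner for the joint $\widetilde J_T$. It is therefore independent of the order.

We have obtained a functor from the poset of nonempty multicurves to Hilbert spaces and unitaries modulo scalars. The realization of this poset is the curve complex, which is simply connected in genus at least two [Ha]. Hence all the spaces $\mathcal H(\Gamma)$ are canonically identified, up to scalars, with one space $\mathcal H_S$.

The construction is natural under orientation-preserving diffeomorphisms, so the mapping class group acts projectively on $\mathcal H_S$. The identification $\mathcal H_S=\mathcal H(\{\gamma\})$ is the required equivariant decomposition. ∎
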